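# Submodular Potentials, Sliding Paths, and Electrons on a Line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be the ground state energy of $N$ electrons on an interval, with Coulomb repulsion, point nuclei and an arbitrary Lipschitz external potential. We prove that a classical randomized algorithm computes $E$ within $\epsilon$ in time polynomial in $N$, $1/\epsilon$ and the size of the potentials. No spectral gap is assumed. The same holds for spinless fermions with any convex pair interaction, on the interval or on a chain, where we also compute the universal density functional. Without convexity the problem on a chain is NP-hard. These results follow from a polynomial time algorithm for the least eigenvalue of $-\Delta+V$ in any dimension, when $V$ is submodular and not necessarily convex.

## 1. Introduction

Let $R\subset[0,1]$ be a finite set containing $0$ and $1$. We think of its points as nuclei with charges $z_r\ge0$. For positions $x=(x_1,\ldots,x_N)\in[0,1]^N$ of $N$ electrons, let

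$$V(x)=\sum_i\Big(v(x_i)-\sum_{r\in R}\frac{z_r}{|x_i-r|}\Big)+\sum_{i<j}\Big(\frac{\alpha}{|x_i-x_j|}+w(|x_i-x_j|)\Big),$$

where $\alpha\ge0$ and $v,w$ are Lipschitz functions on $[0,1]$. A real function $f\in H^1([0,1]^N)$ is *admissible* if it is antisymmetric and vanishes whenever some $x_i$ lies in $R$. The *ground state energy* is

$$E=\inf\Big\{\int\big(|\nabla f|^2+Vf^2\big):\ f\text{ admissible},\ \int f^2=1\Big\}.$$

We say that the system has *size at most* $K\ge1$ if

- $v$ and $w$ are $K$-Lipschitz and bounded by $K$ in absolute value;
- $\alpha\le K$ and $\sum_rz_r\le K$;
- the points of $R$ are multiples of $1/q$ for some integer $q\le K$.

Longer intervals reduce to $[0,1]$ by scaling.

**(1.1) Problem.** Can $E$ be computed within $\epsilon$ in time polynomial in $N$, $K$ and $1/\epsilon$?

This is the electronic structure problem in one dimension. We do not know a reference that poses it in exactly this form, and we know of no earlier polynomial time algorithm for it, classical or quantum. The interaction has long range, the spectral gap can be exponentially small, and the potential can have exponentially many local minima.

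**(1.2) Convex interactions and submodularity.** We prove that the answer is yes if $w$ is convex, and in particular for the pure Coulomb system $w=0$.

A function $U$ on a product of linearly ordered sets is *submodular* if

$$U(x\vee y)+U(x\wedge y)\le U(x)+U(y),$$

where $\vee$ and $\wedge$ are the coordinatewise maximum and minimum. For smooth $U$ this means that $\partial_i\partial_jU\le0$ for $i\neq j$. Every function of one coordinate is submodular, and so is every convex function of a difference $x_j-x_i$. Hence, once the electrons are numbered from left to right, their potential is submodular whatever the external field is. Our main task is to find the least eigenvalue of a Schrödinger operator with a submodular potential.

**(1.3) Earlier work.** The electronic structure problem is QMA-hard in the presence of magnetic fields [SV09] or in a prescribed basis [O+22]. Schuch and Verstraete [SV09] deduce that the universal density functional is hard to compute. General nearest-neighbor Hamiltonians are QMA-hard even on a line [A+09].

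On the positive side, local Hamiltonians on a line with a constant spectral gap can be solved in polynomial time [LVV15]. Path integral Monte Carlo mixes rapidly for local stoquastic chains at inverse temperature $O(\log N)$ [CH21], which is too warm for Problem 1.1. Bravyi and Gosset [BG17] give a polynomial time algorithm for a class of quantum ferromagnets. For convex $V$, the path integral is log-concave and standard sampling methods apply.

Two recent results come closest to ours.

- Chen and Liu [CL26] approximately count integer flows with log-concave edge weights. World lines of particles form a flow, so interactions of range one may be accessible in that way. A long-range interaction, however, is not a product of edge weights.
- Liu and Yin [LY26] approximate any log-supermodular partition function in $d$ Boolean variables in time $\exp\widetilde O(d^{1/3})$. Our path integral is log-supermodular, but its number of variables exceeds $N$. A polynomial algorithm for all such partition functions would settle #BIS, and we do not give one.

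**(1.4) Sliding.** We sample paths in imaginary time that start at the least configuration and end at the greatest one. The Markov chain changes one coordinate at a time and preserves the order of paths. A path can be delayed by one time step through a sequence of such changes, at almost no cost in weight. It follows that the chain soon equilibrates one particular increasing statistic. This forces the highest and the lowest trajectories of the chain to meet.

The monotone coupling is that of Holley [H74] and Propp and Wilson [PW96]. The use of entropy to obtain approximate local stationarity is as in [L+24]. Combining an order with a translation goes back to the sliding method for elliptic equations [BN91], and also appears in the analysis of spatially coupled codes [Y+14]. Shifts of paths in imaginary time are used, as Monte Carlo moves, in [BM99].

Section 2 contains examples and the algorithm. The results are stated in Section 3 and proved in Sections 4–7.

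## 2. Examples and the Algorithm

**(2.1) Molecules on a line.** For $v=w=0$ and $\alpha>0$ we obtain one-dimensional chemistry with impenetrable nuclei, in the sense of [LBG15], confined to a box.

When $\alpha>0$, spin does not affect the energy. Indeed, an $H^1$ function is continuous on almost every coordinate line, and $1/|t|$ is not integrable at $0$. So every spin component of a wave function of finite energy vanishes on the hyperplanes $x_i=x_j$. Its restriction to each of the $N!$ simplices then extends to an admissible function. Thus $E$ is also the ground state energy of electrons with spin.

**(2.2) Fermions on a chain.** Place $N$ spinless fermions on the sites $0,\ldots,m$, some of which may be forbidden, and let

$$H=-\sum_j(c_j^\dagger c_{j+1}+c_{j+1}^\dagger c_j)+\sum_jv(j)\,n_j+\sum_{j<k}w(k-j)\,n_jn_k .$$

We assume that at least $N$ sites are allowed. Convex choices of $w$ include:

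- the power laws $w(d)=d^{-a}$ with $a>0$, and their exponentially screened versions;
- $w(d)=-d$, which is the interaction of the lattice Schwinger model after the gauge field is eliminated;
- $w(1)\ge0$ and $w(d)=0$ for $d>1$, which gives the antiferromagnetic XXZ chain in arbitrary longitudinal fields.

**(2.3) Convexity cannot be dropped.** Given a graph on $\{1,\ldots,n\}$, allow only the sites $s_i=2ni^2+i$. Their positive differences are distinct and no two of them are adjacent. Let $w(s_j-s_i)=1$ for the edges $i<j$, let $w=0$ elsewhere, and let $v=0$. The ground state energy is then the least number of edges spanned by $N$ vertices. It is NP-hard to tell whether this is $0$ or at least $1$.

**(2.4) Weighted paths.** Let $X=\{0,\ldots,m\}^N$ with $m\ge1$. Its least and greatest points are $\mathbf 0$ and $\mathbf m$, and $|x|$ is the sum of the coordinates of $x$. Let $U:X\to[0,K]$ be submodular, where without loss of generality $K\ge N$. We denote by $\lambda(U)$ the least eigenvalue of the operator

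$$(H\psi)(x)=U(x)\psi(x)-\sum_{y\in X:\ \|y-x\|_1=1}\psi(y).$$

Fix a number $\tau$ and an integer $L$, and define $s$ and $\delta$, so that

$$0<\tau\le\frac1{100K},\qquad s=Nm\ln\frac1\tau,\qquad L\ge8s,\qquad\delta=L^{-3}.\tag{2.4.1}$$

Note that $s\ge4$.

A *path* is any sequence $\omega=(x_0,\ldots,x_L)$ in $X$ with $x_0=\mathbf 0$ and $x_L=\mathbf m$. It has $n=N(L-1)\le L^2$ free coordinates, and we order paths coordinatewise. Its length and its weight are

$$\ell(\omega)=\sum_{k=1}^L\|x_k-x_{k-1}\|_1,\qquad W(\omega)=\tau^{\ell(\omega)}\exp\Big\{-\tau\sum_{k=1}^{L-1}U(x_k)+\delta\sum_{k=1}^{L-1}k|x_k|\Big\}.$$

We call the last term in the exponent the *tilt*. It always lies in $[0,1]$. Let $Z(U)=\sum_\omega W(\omega)$ and $\pi=W/Z(U)$.

**(2.5) The Markov chain.** Pick one of the $n$ free coordinates uniformly at random. For $p=0,\ldots,m$, let $\omega^p$ be the current path with this coordinate set to $p$. Draw independent weights $\gamma_0,\ldots,\gamma_m$ with distribution function $\exp(-e^{-t})$. Move to the path $\omega^p$ that maximizes $\ln W(\omega^p)+\gamma_p$.

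By the familiar Gumbel-max identity, $p$ is chosen with probability proportional to $W(\omega^p)$. So this is the heat-bath chain for $\pi$.

**(2.6) Algorithm for computing $\lambda(U)$.**

**Input:** A subroutine evaluating $U$, the numbers $N,m,K$, and $0<\epsilon<1$.

**Output:** A number approximating $\lambda(U)$.

**Algorithm:** Set

$$\tau=\frac{\epsilon}{120K^2},\qquad L=\Big\lceil\frac{12s}{\tau\epsilon}\Big\rceil,\qquad J=\Big\lceil\frac{24K^2}{\epsilon^2}\Big\rceil.$$

For each $j=1,\ldots,J$, run the chain for the potential $(j/J)U$ for $3\cdot10^{10}L^{14}\lceil\ln6J\rceil$ steps, from any path. Let $u_j=L^{-1}\sum_{k=1}^{L-1}U(x_k)$ for the final path. Output

$$-\frac{\ln Z(0)}{\tau L}+\frac1J\sum_{j=1}^Ju_j.$$

Here $Z(0)$ is the $N$-th power of the corresponding sum for one particle, which is computed by multiplying matrices of order $m+1$. The transition probabilities are needed only within an inverse polynomial error. Hence it is enough to evaluate the potentials to logarithmically many bits.

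## 3. Results

We say that a number is *efficiently computable* in given parameters if a classical randomized algorithm finds it within any $0<\epsilon<1$, with probability at least $2/3$, in time polynomial in $1/\epsilon$ and these parameters. Potentials are given by evaluation subroutines. Taking the median of repeated runs makes the failure probability exponentially small.

**(3.1) Theorem.** *For a system of size at most $K$ with convex $w$, the energy $E$ is efficiently computable in $N$ and $K$.*

**(3.2) Theorem.** *In Example 2.2, suppose that $w$ is convex and $|v|,|w|\le K$. Then the ground state energy is efficiently computable in $m$ and $K$.*

Let $H_0$ be the operator of Example 2.2 with $v=0$ and no forbidden sites. For $\rho\in[0,1]^{m+1}$ with $\sum_j\rho_j=N$, let $F(\rho)$ be the least expectation of $H_0$ in a mixed $N$-particle state with mean occupation numbers $\rho$. This is the universal functional of density functional theory.

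**(3.3) Corollary.** *Suppose that $w$ is convex, $|w|\le K$, and $\eta\le\rho_j\le1-\eta$ for all $j$. Then $F(\rho)$ is efficiently computable in $m$, $K$ and $1/\eta$.*

All three statements rest on Part (1) of the next theorem.

**(3.4) Theorem.**

1. *For a submodular $U:\{0,\ldots,m\}^N\to[0,K]$, the eigenvalue $\lambda(U)$ is efficiently computable in $N$, $m$ and $K$.*
2. *Let $V:[0,1]^N\to[0,K]$ be submodular and $K$-Lipschitz in the $\ell^\infty$ norm. Then the least Dirichlet eigenvalue of $-\Delta+V$ is efficiently computable in $N$ and $K$.*

**(3.5) Discussion.** Our exponents are far too large for practical use, and we have not tried to reduce them. The running time is polynomial in $K$ and $1/\epsilon$, not in their logarithms. We prove nothing about a fixed positive temperature. We also do not cover particles with spin and a bounded interaction, such as the Hubbard chain, since they can pass through each other.

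## 4. General Estimates: the Eigenvalue

In Sections 4 and 5 we use the notation of Section 2.4 and assume (2.4.1).

**(4.1) Theorem.** *We have*

$$\Big|\lambda(U)+\frac{\ln Z(U)}{\tau L}\Big|\le30\tau K^2+\frac{3s}{\tau L}.$$

*Proof.* Let $M$ be the symmetric matrix with positive entries

$$M(x,y)=e^{-\tau U(x)/2}\,\tau^{\|x-y\|_1}\,e^{-\tau U(y)/2}.$$

Let $\mu$ be its largest eigenvalue, which is also its operator norm. First we compare $\mu$ with $\lambda=\lambda(U)$.

We can write

$$M=(I+F_0)(I+F_1)\cdots(I+F_N)(I+F_0).$$

Here $I+F_0$ is multiplication by $e^{-\tau U/2}$. For $i\ge1$, the matrix $F_i$ acts on the $i$-th coordinate, with zero diagonal and off-diagonal entries $\tau^{|p-p'|}$. Let $A_i$ be the adjacency matrix in the $i$-th coordinate. Bounding row sums, we get

$$\|F_i\|\le3\tau,\qquad\|F_i-\tau A_i\|\le3\tau^2,\qquad\|F_0\|\le\frac{\tau K}2,\qquad\Big\|F_0+\frac{\tau U}2\Big\|\le\frac{\tau^2K^2}8.$$

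The norms of the $N+2$ perturbations add up to at most $4\tau K<1$. So the terms of order two and higher in the product have total norm at most $16\tau^2K^2$. The terms of order one differ from $-\tau H$ by at most $4\tau^2K^2$. Hence

$$|\mu-(1-\tau\lambda)|\le20\tau^2K^2.$$

Since $-2N\le\lambda\le K$, we have $|\mu-1|\le3\tau K$. Therefore $|\ln\mu|\le1$ and

$$\big|\lambda+\tau^{-1}\ln\mu\big|\le30\tau K^2.\tag{4.1.1}$$

Next we compare $\mu$ with $Z(U)$. The entry $M^L(\mathbf 0,\mathbf m)$ is a sum over paths. It differs from $Z(U)$ only by the tilt and by the two end factors, so

$$M^L(\mathbf 0,\mathbf m)\le Z(U)\le e^2M^L(\mathbf 0,\mathbf m).$$

Every entry of $M$ is at least $e^{-s-1}$, and the entries of $M^{L-2}$ add up to at least $\mu^{L-2}$. Thus

$$e^{-2s-2}\mu^{L-2}\le M^L(\mathbf 0,\mathbf m)\le\mu^L.$$

It follows that $|\ln Z(U)-L\ln\mu|\le2s+4\le3s$. Together with (4.1.1), this proves the theorem. $\square$

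## 5. General Estimates: the Mixing Time

**(5.1) Theorem.** *Let $T=10^9L^{14}$ and let $b$ be a positive integer. After $bT$ steps from any path, the distribution of Chain 2.5 is within $(29/30)^b$ of $\pi$ in total variation.*

**(5.2) Preliminaries.** We run the chain from all paths simultaneously, using the same random coordinates and the same weights $\gamma_p$.

This coupling preserves the order. Indeed, $-\ln W$ is submodular, because $U$ and $|p-p'|$ are. So for $\omega\le\tilde\omega$ the difference $\ln W(\tilde\omega^p)-\ln W(\omega^p)$ is non-decreasing in $p$. Therefore the maximizer for $\tilde\omega$ is almost surely at least the maximizer for $\omega$.

Let $\omega_t^+$ and $\omega_t^-$ be the trajectories started from the greatest and the least path. Every other trajectory stays between them.

We also need a crude lower bound for $\pi$. There are $(m+1)^n$ paths, and each has weight between $e^{-Ls-L}$ and $e$. Hence

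$$\ln\frac1{\pi(\omega)}\le3Ls\le L^2\quad\text{for all }\omega.\tag{5.2.1}$$

For $k=1,\ldots,L$, let $B_k$ be the set of paths with $x_k=x_{k-1}$. Then $B_L=\{x_{L-1}=\mathbf m\}$ is an increasing event and $B_1=\{x_1=\mathbf 0\}$ is a decreasing event. The *delay*

$$S(x_0,\ldots,x_L)=(x_0,x_0,x_1,\ldots,x_{L-1})$$

is a bijection from $B_L$ onto $B_1$. The key observation is that it can be carried out one coordinate at a time.

**(5.3) Lemma.** *There are injective maps $\sigma_0,\ldots,\sigma_n$ from $B_L$ to the set of paths with the following properties.*

1. *The map $\sigma_0$ is the identity, and $\sigma_n=S$.*
2. *The paths $\sigma_{j-1}\omega$ and $\sigma_j\omega$ agree outside one coordinate, which depends on $j$ only.*
3. *We have $\pi(\sigma_j\omega)\le e^2\pi(\sigma_{j'}\omega)$ for all $j$, $j'$ and $\omega$.*
4. *Each $B_k$ is the image of one of these maps.*

*Proof.* Let $\omega=(x_0,\ldots,x_L)\in B_L$. For $1\le k\le L-1$ and $0\le i\le N$, let $y$ take its first $i$ coordinates from $x_{k-1}$ and the others from $x_k$. Define

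$$\sigma_{k,i}\,\omega=(x_0,\ldots,x_{k-1},\,y,\,x_k,\ldots,x_{L-1}).$$

Deleting $y$ recovers $\omega$, so this map is injective.

We observe that $\sigma_{L-1,0}$ is the identity, that $\sigma_{k,N}=\sigma_{k-1,0}$ for $k>1$, and that $\sigma_{1,N}=S$. The maps $\sigma_{k,i-1}$ and $\sigma_{k,i}$ differ only in the $i$-th coordinate of the $k$-th point. Listing the maps with $k$ decreasing and $i$ increasing, we obtain (1) and (2). The image of $\sigma_{k,N}$ is $B_k$, which gives (4).

Finally,

$$\|x_{k-1}-y\|_1+\|y-x_k\|_1=\|x_{k-1}-x_k\|_1,$$

so all the paths $\sigma_{k,i}\omega$ have the same length. Their interior points are $x_1,\ldots,x_{L-2}$ and $y$. Hence their weights differ only through the factor $e^{-\tau U(y)}\in[e^{-1},1]$ and the tilt, which lies in $[0,1]$. This proves (3). $\square$

**(5.4) Lemma.** *We have $\pi(B_L)\ge1/15$.*

*Proof.* A path of length $Nm$ shows that $Z(U)\ge e^{-s-\tau KL}$. Summing over all possible increments, we get

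$$\sum_\omega W(\omega)e^{\ell(\omega)}\le e\Big(\sum_{d\in\mathbb Z}(e\tau)^{|d|}\Big)^{NL}\le e^{1+6\tau NL}.$$

By Jensen's inequality and (2.4.1),

$$\mathbf E_\pi\ell\le1+s+(6N+K)\tau L\le L/2.$$

A path $\omega$ lies outside $B_k$ for at most $\ell(\omega)$ values of $k$. So $\pi(B_k)\ge1/2$ for some $k$. By Parts (3) and (4) of Lemma 5.3, $\pi(B_L)\ge e^{-2}/2>1/15$. $\square$

Now we define the statistic mentioned in Section 1.4. For $\omega\in B_L$, let $r(\omega)=\pi(S\omega)/\pi(\omega)$. The delay raises the index of each of $x_1,\ldots,x_{L-2}$ by one, and replaces the interior point $\mathbf m$ by $\mathbf 0$. Hence

$$r(\omega)=c\,\exp\Big\{\delta\sum_{k=1}^{L-1}|x_k|\Big\},\tag{5.4.1}$$

where $c>0$ does not depend on $\omega$. By Lemma 5.3, $r(\omega)\ge e^{-2}$. Let

$$G=r\,\mathbf 1_{B_L}-\mathbf 1_{B_1}.$$

Then $G$ is an increasing function of the path.

Let $P_j$ denote the heat-bath update of the $j$-th coordinate.

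**(5.5) Lemma.** *Let $\nu$ be a probability measure on paths such that $\|\nu-\nu P_j\|_1\le\eta$ for all $j$. Then $|\mathbf E_\nu G|\le15n\eta$.*

*Proof.* Let $\varphi=\nu/\pi$. Since $S$ maps $B_L$ bijectively onto $B_1$,

$$\mathbf E_\nu G=\sum_{\omega\in B_L}\pi(S\omega)\big(\varphi(\omega)-\varphi(S\omega)\big).$$

We telescope the difference along $\sigma_0,\ldots,\sigma_n$. Number the coordinates so that $\sigma_{j-1}$ and $\sigma_j$ differ in the $j$-th one. The function $\varphi_j=\nu P_j/\pi$ does not depend on this coordinate. Hence

$$|\varphi(\sigma_{j-1}\omega)-\varphi(\sigma_j\omega)|\le|\varphi-\varphi_j|(\sigma_{j-1}\omega)+|\varphi-\varphi_j|(\sigma_j\omega).$$

Multiply by $\pi(S\omega)$ and sum over $\omega\in B_L$. By injectivity and Part (3) of Lemma 5.3, each of the two terms on the right contributes at most

$$e^2\sum_\omega\pi(\omega)\,|\varphi(\omega)-\varphi_j(\omega)|=e^2\|\nu-\nu P_j\|_1.$$

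Summing over $j$, we obtain $|\mathbf E_\nu G|\le2e^2n\eta\le15n\eta$. $\square$

**(5.6) Lemma.** *There is a time $t<T$ at which the distributions of both $\omega_t^+$ and $\omega_t^-$ satisfy the hypothesis of Lemma 5.5 with $\eta=2L^2/\sqrt T$.*

*Proof.* Let $\mathrm{KL}$ denote relative entropy. The chain rule gives

$$\mathrm{KL}(\nu\|\pi)=\mathrm{KL}(\nu\|\nu P_j)+\mathrm{KL}(\nu P_j\|\pi).$$

By convexity, one step of the chain therefore decreases $\mathrm{KL}(\nu\|\pi)$ by at least $n^{-1}\sum_j\mathrm{KL}(\nu\|\nu P_j)$.

By (5.2.1), the two relative entropies add up to at most $2L^2$ at time $0$. So at some step $t<T$ their sum decreases by at most $2L^2/T$. At this time, for both distributions and all $j$,

$$\mathrm{KL}(\nu\|\nu P_j)\le\frac{2nL^2}T\le\frac{2L^4}T.$$

Pinsker's inequality completes the proof. $\square$

*Proof of Theorem 5.1.* Take $t$ and $\eta$ from Lemma 5.6. By Lemma 5.5,

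$$\mathbf E\big(G(\omega_t^+)-G(\omega_t^-)\big)\le30n\eta.\tag{5.6.1}$$

The random variable on the left is non-negative, since $G$ is increasing.

Suppose that $\omega_t^+\in B_L$ and $\omega_t^+\ne\omega_t^-$. If $\omega_t^-\in B_L$, then $r(\omega_t^-)\le e^{-\delta}r(\omega_t^+)$ by (5.4.1). If $\omega_t^-\notin B_L$, the first term of $G(\omega_t^-)$ is zero. In both cases

$$G(\omega_t^+)-G(\omega_t^-)\ge(1-e^{-\delta})\,r(\omega_t^+)\ge\frac{\delta}{2e^2}.$$

By (5.6.1) and Markov's inequality,

$$\mathbf P\{\omega_t^+\in B_L,\ \omega_t^+\neq\omega_t^-\}\le\frac{60e^2n\eta}{\delta}\le\frac{888L^7}{\sqrt T}<\frac1{30}.$$

On the other hand, $\omega_t^+$ lies above a stationary trajectory and $B_L$ is increasing. So $\mathbf P\{\omega_t^+\in B_L\}\ge1/15$ by Lemma 5.4.

Consequently, with probability at least $1/30$ we have $\omega_t^+=\omega_t^-$, and then all trajectories have merged by time $T$. Applying this to $b$ consecutive blocks of $T$ steps, we obtain the theorem. $\square$

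## 6. The Lattice: Proofs

*Proof of Part (1) of Theorem 3.4.* The parameters of Algorithm 2.6 satisfy (2.4.1), and its running time is polynomial. For $0\le\theta\le1$, let

$$\Phi(\theta)=-\frac{\ln Z(\theta U)}{\tau L}.$$

By Theorem 4.1, $|\Phi(1)-\lambda(U)|\le\epsilon/2$.

The function $\Phi$ is concave. Its derivative at $\theta$ is the expectation of $L^{-1}\sum_kU(x_k)\in[0,K]$ under the measure $\pi$ for the potential $\theta U$. Hence

$$\Big|\Phi(1)-\Phi(0)-\frac1J\sum_{j=1}^J\Phi'(j/J)\Big|\le\frac KJ\le\frac\epsilon4.$$

By Theorem 5.1, the $J$ final paths can be coupled with independent exact samples so that they all agree with probability at least $5/6$. For exact samples, $J^{-1}\sum_ju_j$ has expectation $J^{-1}\sum_j\Phi'(j/J)$ and variance at most $K^2/(4J)$. By Chebyshev's inequality, it is within $\epsilon/4$ of its expectation with probability at least $5/6$. Thus the output is within $\epsilon$ of $\lambda(U)$ with probability at least $2/3$. $\square$

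*Proof of Theorem 3.2.* Let $Y\subset X$ be the set of tuples $x_1<\cdots<x_N$ of allowed sites. Extend $w$ linearly to the left of $1$, so that it becomes a convex function on $\{-m,\ldots,m\}$. Let

$$U_0(x)=\sum_iv(x_i)+\sum_{i<j}w(x_j-x_i).$$

This function is submodular on $X$. After adding a constant, we may assume that $0\le U_0\le C$, where $C$ is polynomial in $m$ and $K$.

A hop to a neighboring site does not change the order of the fermions, so it produces no sign. Hence their Hamiltonian is the principal submatrix, indexed by $Y$, of the operator of Section 2.4 with potential $U_0$. Let $\lambda_Y\le C$ be the least eigenvalue of this submatrix.

We replace the restriction to $Y$ by a penalty. Let

$$U(x)=U_0(x)+\Lambda\sum_{i<N}\max\{0,\,x_i-x_{i+1}+1\}+\Lambda\,\#\{i:\ x_i\text{ is forbidden}\},$$

where $\Lambda=C+2N+4N^2/\epsilon$. Then $U$ is submodular, $U=U_0$ on $Y$, and $U\ge\Lambda$ outside $Y$. In particular, $\lambda(U)\le\lambda_Y$.

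Let $\psi$ be a unit vector whose parts on $Y$ and outside $Y$ have norms $a$ and $b$. The adjacency matrix of $X$ has norm at most $2N$, so

$$\langle\psi,H\psi\rangle\ge\lambda_Ya^2+(\Lambda-2N)b^2-4Nab\ge(\lambda_Y-\epsilon)a^2+Cb^2\ge\lambda_Y-\epsilon.$$

Here we used $4Nab\le\epsilon a^2+4N^2b^2/\epsilon$. Thus $|\lambda(U)-\lambda_Y|\le\epsilon$, and Part (1) of Theorem 3.4 applies. $\square$

*Proof of Corollary 3.3.* Let $C\ge\|H_0\|$ be polynomially bounded and let $\Lambda=2C/\eta$. Let $E(v)$ be the ground state energy in the external potential $v$, and let $g(v)=E(v)-\langle v,\rho\rangle$. By the minimax theorem,

$$\max_{\|v\|_\infty\le\Lambda}g(v)=\min_{\rho'}\big(F(\rho')+\Lambda\|\rho'-\rho\|_1\big).$$

We claim that the minimum is attained at $\rho'=\rho$. If $d=\|\rho'-\rho\|_1>0$, then $\rho''=\rho+\eta(\rho-\rho')/d$ lies in $[0,1]^{m+1}$ and has sum $N$. Moreover, $\rho$ is a convex combination of $\rho'$ and $\rho''$, in which $\rho''$ has weight $d/(d+\eta)$. Since $F$ is convex and $|F|\le C$, we get $F(\rho)\le F(\rho')+\Lambda d$, as claimed.

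It remains to maximize $g$ over a cube. The function $g$ is concave and $1$-Lipschitz in each coordinate, and Theorem 3.2 evaluates it within any inverse polynomial error. Average $g$ over shifts from a centered cube of side $\beta=\epsilon/(4m+4)$. This changes $g$ by at most $\epsilon/4$. Each partial derivative of the average is the expectation of a difference quotient of $g$ with step $\beta$. So we can sample bounded gradient estimates with any inverse polynomial bias. Projected stochastic gradient ascent [N+09] then finds an approximate maximizer in polynomially many steps, and we evaluate $g$ there. $\square$

## 7. The Interval: Proofs

We pass to a grid of mesh $h$, where $1/(qh)$ is an integer greater than $N$. Thus the points of $R$ are grid points. Grid functions are required to vanish whenever a coordinate lies in $R$, and their norm is given by $\|u\|^2=h^N\sum u^2$. Let $\nabla_i$ be the difference quotient in the $i$-th coordinate, and let

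$$D(f)=\int|\nabla f|^2,\qquad D_h(u)=\sum_i\|\nabla_iu\|^2.$$

The Slater determinant of the functions $\sin(\pi kqx)$, $k=1,\ldots,N$, on $[0,1/q]$, extended by zero and normalized, is admissible and satisfies

$$D(f)\le10q^2N^3.\tag{7.0.1}$$

Its normalized restriction to the grid satisfies the same bound for $D_h$.

**(7.1) Lemma.** *Let $V:[0,1]^N\to[0,C]$ be $C$-Lipschitz in the $\ell^\infty$ norm. Let $E$ and $E_h$ be the minima of*

$$D(f)+\langle f,Vf\rangle\qquad\text{and}\qquad D_h(u)+\langle u,Vu\rangle$$

*over normalized functions that vanish whenever a coordinate lies in $R$. Antisymmetry is imposed either in both problems or in neither. Put $E_*=10q^2N^3+C$ and $\xi=h\sqrt{NE_*}$. If $\xi\le1/4$, then*

$$|E-E_h|\le10\,\xi E_*.$$

*Proof.* We begin with one variable. The *cell* of a grid point consists of the points within $h/2$ of it. Let $\mathcal Iu$ be the extension of $u$ that is constant on cells, and let $\mathcal Ju$ be its piecewise linear extension. Let $\mathcal Qf$ be the grid function of cell averages of $f$, set to zero on $R$. Then $\mathcal I$ is an isometry, $\mathcal J$ and $\mathcal Q$ are contractions, and

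$$\|(\mathcal Ju)'\|=\|\nabla u\|,\qquad\|\mathcal Ju-\mathcal Iu\|\le h\|\nabla u\|,$$

$$\|\nabla\mathcal Qf\|\le\|f'\|,\qquad\|\mathcal I\mathcal Qf-f\|\le h\|f'\|.$$

The first line is immediate. For the second, restrict $f$ to an interval between consecutive points of $R$ and extend it by odd reflections. Then $\mathcal Qf$ is the cell average at every grid point, including the endpoints. The two inequalities follow from Jensen's inequality and from the Poincaré inequality on a cell.

In $N$ variables we use the tensor powers of these maps, which preserve antisymmetry. Changing one tensor factor at a time, we get

$$D(\mathcal Ju)\le D_h(u),\qquad\|\mathcal Ju-\mathcal Iu\|\le h\sqrt{ND_h(u)},$$

$$D_h(\mathcal Qf)\le D(f),\qquad\|\mathcal I\mathcal Qf-f\|\le h\sqrt{ND(f)}.$$

By (7.0.1), both $E$ and $E_h$ are at most $E_*$. Since $V\ge0$, so are the kinetic energies of the minimizers.

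Now let either $f$ be a minimizer and $u=\mathcal Qf$, or $u$ be a minimizer and $f=\mathcal Ju$. In both cases $\|f-\mathcal Iu\|\le\xi$, and both functions have norm at most $1$. Their potential energies differ by at most $Ch+2C\xi\le3C\xi$. The image of the minimizer has no larger kinetic energy and has norm at least $1-\xi$. If $E'$ is the minimum we started from, the other minimum is therefore at most

$$\frac{E'+3C\xi}{(1-\xi)^2}\le(E'+3C\xi)(1+4\xi)\le E'+10\,\xi E_*.\qquad\square$$

*Proof of Part (2) of Theorem 3.4.* Apply Lemma 7.1 with $R=\{0,1\}$, without antisymmetry, and with an inverse polynomial $h$ such that $|E-E_h|\le\epsilon/2$. Identify the interior grid points with $X$. Then

$$E_h=h^{-2}\big(2N+\lambda(h^2V)\big),$$

and $h^2V$ is submodular on $X$. By Part (1), we can compute $\lambda(h^2V)$ within $h^2\epsilon/2$. $\square$

*Proof of Theorem 3.1.* First we remove the singularities. For $a>0$, let

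$$g_a(t)=\begin{cases}1/t&\text{if }t\ge a,\\(2a-t)/a^2&\text{if }0\le t<a.\end{cases}$$

This function is convex and Lipschitz, and

$$0\le g_a(t)\le\frac1t\le g_a(t)+\frac a{t^2}.$$

Let $V_a$ be obtained from $V$ by replacing every reciprocal distance $1/t$ with $g_a(t)$. Let $E_a$ be the corresponding ground state energy, and put $V_0=V$.

An admissible $f$ vanishes when $x_i$ equals a point of $R$ or another coordinate. If $y$ is such a point or coordinate, Hardy's inequality gives

$$\int\frac{f^2}{(x_i-y)^2}\le4\int(\partial_if)^2.\tag{7.1.1}$$

Let $f$ be normalized. By (7.1.1) and the Cauchy–Schwarz inequality, for every $a\ge0$,

$$|\langle f,V_af\rangle|\le KN^2+4KN^{3/2}\sqrt{D(f)}\le\tfrac12D(f)+9K^2N^3.$$

Together with (7.0.1), this shows that for every $a\ge0$ the infimum can be restricted to functions with $D(f)\le66K^2N^3$. For such functions, (7.1.1) gives

$$|\langle f,(V-V_a)f\rangle|\le8aKN\,D(f)\le528\,aK^3N^4.$$

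We choose $a=\epsilon/(1600K^3N^4)$, so that $|E-E_a|\le\epsilon/3$.

After adding a constant, $V_a$ satisfies the hypothesis of Lemma 7.1 with $C$ polynomial in $N$, $K$ and $1/\epsilon$. So for an inverse polynomial $h$, the antisymmetric grid energy is within $\epsilon/3$ of $E_a$.

This grid energy equals $h^{-2}(2N+E')$, where $E'$ is the ground state energy of Example 2.2 with $m=1/h$. The forbidden sites are those of $R$, and the pair interaction is

$$d\longmapsto h^2\big(\alpha g_a(hd)+w(hd)\big),$$

which is convex. By Theorem 3.2, we can compute $E'$ within $h^2\epsilon/3$ in polynomial time. $\square$
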